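\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title[Szpiro's inequality without the conductor]
{Szpiro's inequality without the conductor \\
and rational points on moduli spaces of curves \\
over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Szpiro's inequality, stable curve, Bombieri--Lang conjecture,
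positive characteristic}
\subjclass{Primary 14H10, 14G17; Secondary 11G30, 14G05}

\begin{abstract}
Let $X \to B$ be a generically smooth stable curve of genus $g$, with non-zero
Kodaira--Spencer class, over a projective curve of genus $b$.
Szpiro bounded $\omega_{X/B}^2$, in any characteristic, in terms of $g$, $b$ and
the number of singular fibers. We prove that a singular fiber need not be counted
when all its nodes have thickness at least $5$. For $g \geq 40$ in characteristic
different from two, thickness $3$ suffices, and this is optimal.
We deduce the Bombieri--Lang conjecture over global function fields, with empty
exceptional set, for the moduli space of smooth curves of genus $g \geq 2$ with a
Prym level structure of level $\ell \geq 3$, provided $(g,\ell) \neq (2,3)$:
its non-constant rational points form finitely many Frobenius orbits.
\end{abstract}

\maketitle

\section*{Introduction}

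Unless a finite field is mentioned, the ground field $k$ is algebraically closed of
characteristic $p \geq 0$.

Let $B$ be a smooth projective curve of genus $b$ over $k$. By a
\emph{stable fibration} of genus $g \geq 2$ we mean a stable curve $f : X \to B$
of genus $g$ with smooth generic fiber. At a node $P$ of a fiber, $X$ is given
\'etale locally by $xy = t^{n_P}$, where $t$ is a local parameter of $B$.
The integer $n_P$ is the \emph{thickness} of $P$.
If the Kodaira--Spencer class of $f$ is non-zero, then Szpiro's inequality
\cite{Sz} reads
\[
\omega_{X/B}^2 \leq 4g(g-1)(2b-2+s),
\]
where $s$ is the number of singular fibers. It bounds the height of the
\emph{integral} points of the moduli space of curves, for which the places of bad
reduction are prescribed. To treat \emph{rational} points, one has to remove $s$.
Our main result does so under a local condition at the nodes
(cf. Theorem~\ref{thm:main}).

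\begin{MainTheorem}[$p \geq 0$]
\label{thm:A}
Assume one of the following.
\begin{enumerate}
\item[(i)] $m = 5$ and $g \geq 2$.
\item[(ii)] $m = 4$ and $g \geq 5$.
\item[(iii)] $m = 3$, $g \geq 40$ and $p \neq 2$.
\end{enumerate}
Let $f : X \to B$ be a stable fibration of genus $g$ with non-zero
Kodaira--Spencer class, and let $s_{<m}$ be the number of fibers containing a node
of thickness less than $m$. Then
\[
\omega_{X/B}^2 \leq 104\,(g-1)^2\,(2b-2+s_{<m}).
\]
\end{MainTheorem}

The number $3$ is optimal. For every $g$, every $B$ and every $p \neq 2$, there are
stable fibrations with non-zero Kodaira--Spencer class, with all thicknesses at
least $2$, and with $\omega_{X/B}^2$ arbitrarily large
(cf. Proposition~\ref{prop:example}).

Stable fibrations whose nodes have thickness at least $m$ are the points, in the
sense of Campana, of the moduli stack of stable curves with multiplicity $m$ along
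every local branch of the boundary. Thus Theorem~\ref{thm:A} gives, for these
orbifolds, the boundedness predicted by the function field form of Campana's
orbifold Mordell conjecture \cite{Ca} (cf. Corollary~\ref{cor:campana}).

Over the complex numbers, statements of this kind follow from the Miyaoka--Yau
inequality for surfaces with quotient singularities \cite{Mi}, as applied to
fibrations by Vojta \cite{Vo} and Tan \cite{Ta}. That inequality is false in positive
characteristic, and it is there that Theorem~\ref{thm:A} is new.
Szpiro's inequality, combined with the slope inequality \eqref{eqn:slope} below,
removes $s$ only when all thicknesses exceed $4g(2g+1)$.
The Arakelov inequalities in positive characteristic of Lu--Sheng--Zuo \cite{LSZ}
and Sun--Xu \cite{SX} also contain a term counting bad fibers.

The origin of the number $3$ is easy to see in the simplest case.
Suppose that the cotangent bundle of $X$ is strongly semistable on the generic
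fiber. Bogomolov's inequality on the orbifold attached to $X$ then gives
\[
\omega_{X/B}^2 \leq (4g-4)(2b-2) + \sum_P \frac{4}{n_P}.
\]
For large $g$, the slope inequality bounds the left side from below by nearly
$\sum_P n_P/2$. Hence the nodes can be absorbed as soon as $n_P^2 > 8$.
In general the cotangent bundle is unstable on the generic fiber, and in positive
characteristic its destabilizing subsheaf may be big. We show that a node can
do harm only if a certain tangency divisor passes through it, and that each such
passage raises the degree of $\omega_{X/B}$ on that divisor by enough to compensate.

\medskip
Our application concerns level structures. Over the complex numbers, moduli spaces
of curves and of abelian varieties become hyperbolic when the level is large
\cite{Na}, \cite{HT}, \cite{Br}. In positive characteristic this fails for the usual
level structures: the genus two pencils of Moret-Bailly \cite{MB} give rational
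curves at every level prime to $p$. It turns out to hold, from level $3$ on, for
the Prym level structures introduced by Looijenga \cite{Lo}.
For $\ell \geq 3$, let $\mathcal{P}_{g,\ell}$ be the fine moduli scheme over
$\ZZ[1/2\ell]$ of connected \'etale $(\ZZ/2)^{2g}$-coverings
$\widetilde{C} \to C$ of smooth curves of genus $g$, together with a level $\ell$
structure on the Jacobian of $\widetilde{C}$. We prove the following form of the
conjectures of Bombieri and Lang (cf. Theorem~\ref{thm:BL}).

\begin{MainTheorem}[$p \nmid 2\ell$]
\label{thm:B}
Let $g \geq 2$ and $\ell \geq 3$, with $(g,\ell) \neq (2,3)$.
\begin{enumerate}
\item[(1)] If $K$ is a global function field of characteristic $p$, then the
non-constant points of $\mathcal{P}_{g,\ell}(K)$ are the images of a finite set
under the iterates of the Frobenius endomorphism.
\item[(2)] Every rational map from an abelian variety over $k$ to
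$\mathcal{P}_{g,\ell} \otimes k$ is constant. In particular,
$\mathcal{P}_{g,\ell} \otimes k$ contains no curve of geometric genus $0$ or $1$.
\end{enumerate}
\end{MainTheorem}

We do not determine the optimal thickness for $g < 40$ or for $p = 2$. Nor do we
treat the moduli space without level structure, where nodes of thickness one
occur. For a different, cohomological, approach to rational curves on moduli spaces
of pointed curves of genus one, see Sawin \cite{Sa}.

\section{Lower bounds for the degree of the relative canonical divisor}
\label{sec:degree}

In this section, we estimate the degree of $\omega_{X/B}$ on a curve in terms of the
way the curve meets the singular fibers.

Let $f : X \to B$ be a stable fibration of genus $g$. The surface $X$ has only
singularities of type $A$, so it is normal and $\QQ$-factorial. We write $F$ for the
class of a fiber, and set
\[
\omega = \omega_{X/B}, \qquad \kappa = (\omega^2), \qquad \delta = \sum_P n_P,
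\]
where $P$ runs over the nodes of all fibers.
We use two known facts, both valid in any characteristic. First, $\kappa$ is the
degree on $B$ of an ample $\QQ$-line bundle on the coarse moduli space
$\overline{M}_g$ (\cite{Mu}, \cite{Co}). So $\kappa \geq 0$, and $\kappa > 0$ if the
Kodaira--Spencer class is non-zero. Second, we have the slope inequality
$g\kappa \geq 4(g-1)\deg f_*\omega$. It is due to Cornalba--Harris \cite{CH} and
Xiao \cite{Xi} in characteristic zero, and to Moriwaki \cite{Mo1} in general.
By Noether's formula $12 \deg f_*\omega = \kappa + \delta$, it is equivalent to
\begin{equation}
\label{eqn:slope}
\delta \leq \frac{2g+1}{g-1}\,\kappa.
\end{equation}

\begin{Lemma}[$p \geq 0$]
\label{lem:hodge}
Let $D$ be a $\QQ$-divisor on $X$, or on a partial resolution of $X$, and let
$\tau = (D \cdot F)/(2g-2)$. Then
\[
(D^2) \leq 2\tau(\omega \cdot D) - \tau^2\kappa.
\]
\end{Lemma}

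\begin{proof}
The class $D - \tau\omega$ is orthogonal to $F$, which is numerically non-trivial and
has square zero. By the Hodge index theorem, $(D-\tau\omega)^2 \leq 0$.
\end{proof}

For an irreducible component $\Gamma$ of a fiber, let $g(\Gamma)$ be its geometric
genus and $r(\Gamma)$ the number of points of its normalization lying over nodes of
the fiber. By stability,
\begin{equation}
\label{eqn:vertical}
(\omega \cdot \Gamma) = 2g(\Gamma) - 2 + r(\Gamma) \geq \frac{r(\Gamma)}{3}.
\end{equation}
We call $\Gamma$ \emph{small} if it is a smooth rational curve, $r(\Gamma)$ is $3$ or
$4$, and all nodes on $\Gamma$ have thickness at least $3$. For a small component we
put
\[
\epsilon(\Gamma) =
\begin{cases}
(g-2)/g & \text{if $r(\Gamma) = 3$}, \\
2(g-4)/(3g) & \text{if $r(\Gamma) = 4$}.
\end{cases}
\]
The next lemma refines Szpiro's estimate \cite{Sz} for the self-intersection of a
section.

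\begin{Lemma}[$p \geq 0$]
\label{lem:horizontal}
Let $H$ be a horizontal prime divisor on $X$ passing through at least $N$ nodes of
thickness at least $3$. Let $\mathcal{G}$ be a set of small components, each of which
meets $H$ at some point that is not a node. Then
\[
(\omega \cdot H) \geq \frac{2(g-1)}{3g}\,N
+ \sum_{\Gamma \in \mathcal{G}} \epsilon(\Gamma).
\]
\end{Lemma}

\begin{proof}
Let $B'$ be the normalization of $H$. Whether or not $B' \to B$ is separable,
$X' = X \times_B B' \to B'$ is a stable fibration. Its relative canonical divisor
$\omega'$ is the pull-back of $\omega$, and it has a tautological section $\sigma$
with $(\omega' \cdot \sigma) = (\omega \cdot H)$. Thicknesses are multiplied by
ramification indices under this base change.

Suppose that $\sigma$ passes through a node of $X'$ of thickness $n$. On the minimal
resolution of $X'$, the strict transform of $\sigma$ meets the $i$-th curve of the
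exceptional chain, for some $1 \leq i \leq n-1$. The strict transform has
self-intersection $-(\omega \cdot H)$ by adjunction. Therefore, on $X'$,
\[
(\sigma^2) = -(\omega \cdot H) + \sum \frac{i(n-i)}{n},
\]
the sum being over the nodes on $\sigma$. Each term is at least $1 - 1/n$, and at
least $N$ of these nodes have $n \geq 3$. Thus
$(\sigma^2) \geq -(\omega \cdot H) + 2N/3$.

For each $\Gamma \in \mathcal{G}$, choose a point of $B'$ mapping to a point of
$H \cap \Gamma$ that is not a node. Let $\Gamma'$ be the copy of $\Gamma$ in the
fiber of $X'$ over the chosen point. These curves lie in distinct fibers, and
\[
(\sigma \cdot \Gamma') = 1, \qquad
(\omega' \cdot \Gamma') = r(\Gamma) - 2, \qquad
({\Gamma'}^2) = -\sum_{P \in \Gamma'} \frac{1}{n_P} \geq -\frac{r(\Gamma)}{3}.
\]
Apply Lemma~\ref{lem:hodge} on $X'$ to $\sigma + \sum \Gamma'$, for which
$\tau = 1/(2g-2)$. Since $({\omega'}^2) \geq 0$, we obtain
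\[
-(\omega \cdot H) + \frac{2N}{3}
+ \sum_{\Gamma \in \mathcal{G}} \left( 2 - \frac{r(\Gamma)}{3} \right)
\leq \frac{1}{g-1}
\left( (\omega \cdot H) + \sum_{\Gamma \in \mathcal{G}} (r(\Gamma)-2) \right).
\]
Solving for $(\omega \cdot H)$ gives the lemma.
\end{proof}

\begin{Corollary}[$p \geq 0$]
\label{cor:third}
The divisor $\omega$ is nef. If an effective Weil divisor $R$ on $X$ passes through
$N$ nodes of thickness at least $3$, then $(\omega \cdot R) \geq N/3$.
\end{Corollary}

\begin{proof}
Apply \eqref{eqn:vertical} to the vertical components, and
Lemma~\ref{lem:horizontal} with $\mathcal{G} = \emptyset$ to the horizontal ones.
Note that $2(g-1)/(3g) \geq 1/3$.
\end{proof}

\section{The cotangent bundle of the twisted model}
\label{sec:bundle}

We keep the notation of \S\ref{sec:degree}, and assume that the Kodaira--Spencer
class of $f$ is non-zero. Fix an integer $m \geq 3$. Let $T \subset B$ be the set of
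points whose fiber contains a node of thickness less than $m$, and put
\[
\Xi = \omega_B(T), \qquad \xi = \deg \Xi = 2b-2+s_{<m}.
\]
Let $\Sigma$ be the set of nodes $P$ such that $f(P) \notin T$ and $n_P$ is invertible
in $k$. We set
\begin{equation}
\label{eqn:nu}
\nu = \sum_{P \in \Sigma} \frac{1}{n_P},
\qquad\text{so that}\qquad \nu \leq \frac{\delta}{m^2}.
\end{equation}

Let $\XX \to X$ be the following modification. At a node outside $\Sigma$, we take
the minimal resolution. At $P \in \Sigma$, we take the orbifold chart
\[
x = u^{n}, \qquad y = v^{n}, \qquad t = uv \qquad (n = n_P),
\]
on which $\mu_n$ acts with weights $(1,-1)$, as for the twisted curves of \cite{AV}.
Then $\XX$ is a smooth proper Deligne--Mumford stack of dimension two, with
projective coarse space. We use intersection theory with rational coefficients on
$\XX$ \cite{Vi}. The reduced point of $\XX$ over $P \in \Sigma$ has degree $1/n_P$.
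We denote by $\mathfrak{m}$ the ideal of the union of these points, and we keep the
letters $\omega$, $F$, $\Xi$ for their pull-backs to $\XX$.

\begin{Lemma}[$p \geq 0$]
\label{lem:bundle}
There are a vector bundle $E$ of rank two on $\XX$ and an exact sequence
\[
0 \to \Xi \to E \to \mathfrak{m}\,\omega \to 0.
\]
Near the points of $\Sigma$, and on the smooth locus of $f$ over $B \setminus T$,
we have $E = \Omega^1_{\XX}$ and the maps are the natural ones.
\end{Lemma}

\begin{proof}
On the smooth locus of $f$, let $E$ be the sheaf of $1$-forms with logarithmic poles
along $f^{-1}(T)$. It is an extension of $\omega$ by $\Xi$. At a node, $\omega$ is
generated by the image of $dx/x$, and $dx/x + dy/y = n_P\,dt/t$.

At a node over $T$, the forms $dt/t$ and $dx/x$ are a basis of $E$ on a punctured
neighborhood. At a node not over $T$ whose thickness is zero in $k$, the same is true
of $dt$ and $dx/x = -dy/y$. In both cases $E$ extends across the node as an extension
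of $\omega$ by $\Xi$, and we pull it back to the resolution.

At $P \in \Sigma$, the chart is \'etale over $X$ outside the origin, so $E$ extends as
the sheaf with basis $du, dv$. The first map sends $dt$ to $v\,du + u\,dv$. With
respect to the generator $du/u$ of $\omega$, the second sends
$\alpha\,du + \beta\,dv$ to $\alpha u - \beta v$. This is the Koszul resolution of
$\mathfrak{m}$.
\end{proof}

Put $V = E \otimes \Xi^{-1}$. Then $c_1(V) \equiv \omega - \xi F$ and
$\deg c_2(V) = \nu$, so that
\begin{equation}
\label{eqn:disc}
\deg\left( c_1(V)^2 - 4c_2(V) \right) = \kappa - (4g-4)\xi - 4\nu.
\end{equation}
Let $C$ be the geometric generic fiber of $f$. The restriction $V_C$ is the extension
of $\omega_C$ by $\OO_C$ given by the Kodaira--Spencer class. In particular, this
extension does not split.

Two standard facts will be used. The maximal destabilizing subsheaf of a bundle on the
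generic fiber is compatible with extension of the base field
\cite[Theorem~1.3.7]{HL}. A saturated subsheaf $A$ of rank one in a bundle $W$ of
rank two on $\XX$ is invertible, and
\begin{equation}
\label{eqn:c2}
\deg c_2(W) = \bigl( A \cdot (c_1(W) - A) \bigr) + \deg Z,
\end{equation}
where $Z$ is the finite substack on which $A \to W$ vanishes.

We first consider the semistable case. The use of the canonical connection in its
proof is a standard device; compare \cite{SB}.

\begin{Proposition}[$p \geq 0$]
\label{prop:semistable}
Assume that $V_C$ is semistable. If $p = 0$, then $(4g-4)\xi \geq \kappa - 4\nu$.
If $p > 0$, then
\[
(4g-4)\xi \geq \kappa - 4\nu - \frac{(\kappa-\nu)^2}{p^2\kappa}.
\]
\end{Proposition}

\begin{proof}
Suppose first that $V_C$ is strongly semistable, that is, it remains semistable on
every finite covering of $C$. This is automatic if $p = 0$. For $p > 0$ it is
equivalent to the semistability of all Frobenius pull-backs, since separable
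coverings preserve semistability.

Choose a finite surjective morphism $Y \to \XX$ from a normal projective surface
\cite{Vi}. After replacing $Y$ by a further finite covering, we may assume that
$Y \to B$ factors through a smooth projective curve $B'$, and that the generic fiber
of $Y \to B'$ is smooth and geometrically connected.
The relative Bogomolov inequality \cite[Corollary~7.4]{Mo2}, valid in any
characteristic, gives $\deg(4c_2 - c_1^2) \geq 0$ for every bundle of rank two on $Y$
that is strongly semistable on the geometric generic fiber. Applying it to the
pull-back of $V$ and using \eqref{eqn:disc}, we get $(4g-4)\xi \geq \kappa - 4\nu$.

Otherwise $p > 0$, and there is a least $e \geq 1$ such that $W = (\Fr^e)^*V$ is
unstable on $C$. Here $\Fr$ is the absolute Frobenius morphism. Put $q = p^e$, and let
$A \subset W$ be the saturated subsheaf that destabilizes $W_C$. We set
\[
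L = \frac{2A - c_1(W)}{q}, \qquad \tau = \frac{(L \cdot F)}{2g-2} > 0.
\]
By \eqref{eqn:disc} and \eqref{eqn:c2},
\begin{equation}
\label{eqn:L}
(L^2) \geq \kappa - (4g-4)\xi - 4\nu.
\end{equation}

Let $\nabla$ be the canonical connection on the Frobenius pull-back $W$. The natural
map $\Omega^1_{\XX} \to \omega$ has its image in $\mathfrak{m}\,\omega$. Hence
$a \otimes a \mapsto a \wedge \nabla a$ defines an $\OO_{\XX}$-linear map
\[
A^{\otimes 2} \to \det W \otimes \mathfrak{m}\,\omega.
\]
If it were zero, then $A_C$ would be preserved by the connection. By Cartier descent
it would come from a destabilizing subbundle of $(\Fr^{e-1})^*V_C$, contrary to the
choice of $e$. So its divisor of zeros is an effective divisor $R \equiv \omega - qL$
passing through every point of $\Sigma$. Corollary~\ref{cor:third}, applied to the
image of $R$ in $X$, gives $(\omega \cdot R) \geq \#\Sigma/3 \geq \nu$.
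Thus $(\omega \cdot L) \leq (\kappa-\nu)/q$, and by Lemma~\ref{lem:hodge},
\[
(L^2) \leq \frac{2\tau(\kappa-\nu)}{q} - \tau^2\kappa
\leq \frac{(\kappa-\nu)^2}{q^2\kappa}.
\]
Together with \eqref{eqn:L} and $q \geq p$, this proves the proposition.
\end{proof}

\section{Proof of Szpiro's inequality without the conductor}

We continue with the notation of \S\ref{sec:bundle}, and turn to the unstable case.
Put
\[
\beta_3 = \frac{25}{54}, \qquad \beta_m = \frac{1}{3(m-3)} \quad (m \geq 4).
\]

\begin{Proposition}[$p \geq 0$]
\label{prop:unstable}
Assume that $V_C$ is not semistable. If $m = 3$, assume also that $g \geq 6$.
Then there is an integer $d \geq 1$ with
\[
(2g-2)^2\,\xi \geq d\,(\kappa - \beta_m\delta).
\]
\end{Proposition}

\begin{proof}
Let $A \subset V$ be the saturated subsheaf that destabilizes $V_C$, so that
$(A \cdot F) > g-1$. The composition $A \to \omega \otimes \Xi^{-1}$ is non-zero,
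because $A_C$ has positive degree. Let $\DD$ be its divisor of zeros on $\XX$, and
$D$ the push-forward of $\DD$ to $X$. Then $A \equiv \omega - \xi F - \DD$.
We set
\[
d = (D \cdot F), \qquad \tau = \frac{d}{2g-2}.
\]
We have $d \geq 1$ since the extension $V_C$ does not split, and $\tau < 1/2$ since
$(A \cdot F) > g-1$.

Let $\Sigma_1$ be the set of points of $\Sigma$ at which $A \to V$ does not vanish.
Each $P \in \Sigma \setminus \Sigma_1$ contributes at least $1/n_P$ to $\deg Z$ in
\eqref{eqn:c2}. Hence
\[
\bigl( (\omega - \xi F - \DD) \cdot \DD \bigr)
\leq \sum_{P \in \Sigma_1} \frac{1}{n_P} \leq \frac{\#\Sigma_1}{m}.
\]
By Lemma~\ref{lem:hodge}, it follows that
\[
d\,\xi \geq \tau^2\kappa + (1-2\tau)(\omega \cdot D) - \frac{\#\Sigma_1}{m}.
\]
It is therefore enough to prove
\begin{equation}
\label{eqn:goal}
\frac{\#\Sigma_1}{m} \leq (1-2\tau)(\omega \cdot D) + \beta_m\tau^2\delta,
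\end{equation}
for this gives $d\,\xi \geq \tau^2(\kappa - \beta_m\delta)$, which is our assertion.

\begin{Claim}
\label{claim:smooth}
Through each $P \in \Sigma_1$ there passes exactly one component of $D$. It has
multiplicity one in $D$, and it has only one branch at $P$.
\end{Claim}

Indeed, in the chart at $P$, the sheaf $A \otimes \Xi$ is generated by a form
$\alpha\,du + \beta\,dv$ that does not vanish at the origin. The equation
$\alpha u - \beta v$ of $\DD$ vanishes at the origin and has a non-zero linear term.
So $\DD$ is a smooth curve through the origin, and the claim follows.

\medskip
Suppose that $m \geq 4$. By Claim~\ref{claim:smooth} and Corollary~\ref{cor:third},
$(\omega \cdot D) \geq \#\Sigma_1/3$. Moreover $\delta \geq m\,\#\Sigma_1$.
Thus \eqref{eqn:goal} follows from the identity
\[
\frac{1-2\tau}{3} + \frac{m\,\tau^2}{3(m-3)} - \frac{1}{m}
= \frac{m}{3(m-3)} \left( \tau - \frac{m-3}{m} \right)^2.
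\]

From now on, let $m = 3$ and $g \geq 6$. Here Corollary~\ref{cor:third} is too weak,
because of rational components with few nodes.
For a component $\Gamma$ of $D$, let $a(\Gamma)$ be the number of points of
$\Sigma_1$ on $\Gamma$. By Claim~\ref{claim:smooth},
$\#\Sigma_1 = \sum_{\Gamma} a(\Gamma)$.
We say that a vertical component $\Gamma$ of $D$ is \emph{deficient} if
\[
(\omega \cdot \Gamma) < \frac{5}{9}\,a(\Gamma).
\]
Since $a(\Gamma) \leq r(\Gamma)$, formula \eqref{eqn:vertical} shows that a deficient
component has $g(\Gamma) = 0$ and is one of the following.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
(r(\Gamma), a(\Gamma)) & (3,2) & (3,3) & (4,4) \\
\hline
\frac{5}{9}a(\Gamma) - (\omega \cdot \Gamma) & 1/9 & 2/3 & 2/9
\end{array}
\]
By Claim~\ref{claim:smooth}, a singular point of $\Gamma$ is not in $\Sigma_1$, so it
would force $r(\Gamma) - a(\Gamma) \geq 2$. Hence $\Gamma$ is smooth. It meets
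$\Sigma$, so it does not lie over $T$. Consequently every deficient component is small.

\begin{Claim}
\label{claim:meet}
If $\Gamma$ is deficient of type $(3,3)$ or $(4,4)$, then some horizontal component of
$D$ meets $\Gamma$ at a point that is not a node.
\end{Claim}

All nodes on $\Gamma$ belong to $\Sigma_1$. So $\Gamma$ may be regarded as a smooth
substack of $\XX$, near which $E = \Omega^1_{\XX}$ and $\Xi$ is trivial.
The map $A|_{\Gamma} \to \Omega^1_{\XX}|_{\Gamma}$ is non-zero, because $A$ is
saturated. Its composition with $\Omega^1_{\XX}|_{\Gamma} \to \Omega^1_{\Gamma}$ is
zero, because $\Gamma \subset \DD$ and $\Omega^1_{\Gamma}$ agrees with
$\omega|_{\Gamma}$ at the generic point. Hence $A|_{\Gamma}$ injects into the conormal
bundle of $\Gamma$, and $(A \cdot \Gamma) \leq -(\Gamma^2)$. In other words,
\[
\bigl( (D - \Gamma) \cdot \Gamma \bigr) \geq (\omega \cdot \Gamma) > 0.
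\]
By Claim~\ref{claim:smooth}, the effective divisor $D - \Gamma$ contains no node of
the fiber lying on $\Gamma$. So one of its components meets $\Gamma$ elsewhere, and
such a component is horizontal. This proves the claim.

\medskip
Assign to each deficient component of type $(3,3)$ or $(4,4)$ one horizontal component
as in Claim~\ref{claim:meet}. Apply Lemma~\ref{lem:horizontal} to each horizontal
component $H$ of $D$, with $N = a(H)$ and with $\mathcal{G}$ the set of components to
which $H$ is assigned. As $g \geq 6$, we have $2(g-1)/(3g) \geq 5/9$. Also
$\epsilon(\Gamma) \geq 2/3$ if $r(\Gamma) = 3$, and $\epsilon(\Gamma) \geq 2/9$ if
$r(\Gamma) = 4$. So the deficiencies of these two types are made up.
If $N_0$ denotes the number of deficient components of type $(3,2)$, then summing over
all components of $D$ gives
\[
(\omega \cdot D) \geq \frac{5}{9}\,\#\Sigma_1 - \frac{N_0}{9}.
\]
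Each component of type $(3,2)$ contains a node outside $\Sigma_1$, of thickness at
least $3$, and a node lies on at most two components. Therefore
\[
\delta \geq 3\,\#\Sigma_1 + \frac{3}{2}N_0,
\qquad\text{and also}\qquad \#\Sigma_1 \geq 2N_0.
\]
Using these three inequalities, we find
\begin{align*}
(1-2\tau)(\omega \cdot D) + \frac{25}{54}\tau^2\delta - \frac{\#\Sigma_1}{3}
& \geq \frac{(5\tau-2)^2}{18}\,\#\Sigma_1
+ \left( \frac{25}{36}\tau^2 - \frac{1-2\tau}{9} \right) N_0 \\
& \geq \frac{125\tau^2 - 72\tau + 12}{36}\,N_0.
\end{align*}
The last quadratic polynomial has discriminant $72^2 - 6000 < 0$, so it is positive.
This proves \eqref{eqn:goal} for $m = 3$.
\end{proof}

\begin{Theorem}[$p \geq 0$]
\label{thm:main}
If one of the conditions \textup{(i)}, \textup{(ii)}, \textup{(iii)} of
Theorem~\textup{\ref{thm:A}} holds, then $\kappa \leq 104(g-1)^2\xi$.
\end{Theorem}

\begin{proof}
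Recall that $\kappa > 0$. Put $z = \nu/\kappa$. From \eqref{eqn:slope} and
\eqref{eqn:nu} we get the following bounds.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccc}
& \text{(i)} & \text{(ii)} & \text{(iii)} \\
\hline
\text{upper bound for } \delta/\kappa & 5 & 11/4 & 27/13 \\
\text{upper bound for } z & 1/5 & 11/64 & 3/13 \\
\text{lower bound for } 1 - \beta_m\delta/\kappa & 1/6 & 1/12 & 1/26
\end{array}
\]
If $V_C$ is not semistable, then Proposition~\ref{prop:unstable} gives
$(2g-2)^2\xi \geq \kappa/26$, as required.

Suppose that $V_C$ is semistable. For $c \geq 2$, the function
$h_c(z) = 1 - 4z - (1-z)^2/c^2$ is decreasing on $[0,1]$.
In cases (i) and (ii), Proposition~\ref{prop:semistable} gives
\[
(4g-4)\xi \geq h_2(1/5)\,\kappa = \frac{\kappa}{25},
\]
so that $\kappa \leq 100(g-1)\xi$. In case (iii) we have $p \neq 2$, and it gives
\[
(4g-4)\xi \geq h_3(3/13)\,\kappa = \frac{17}{1521}\,\kappa > \frac{\kappa}{90},
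\]
so that $\kappa \leq 360(g-1)\xi$, where $g \geq 40$. Both bounds are at most
$104(g-1)^2\xi$.
\end{proof}

\begin{Corollary}[$p \geq 0$]
\label{cor:campana}
Let $m$, $g$ and $p$ be as in Theorem~\textup{\ref{thm:A}}. Consider the stable
fibrations of genus $g$ over $B$ with non-zero Kodaira--Spencer class and with all
thicknesses at least $m$.
\begin{enumerate}
\item[(1)] They satisfy $0 < \kappa \leq 208(g-1)^2(b-1)$. In particular, there are
none if $b \leq 1$.
\item[(2)] If $B$ is defined over a finite field, then those defined over that field
induce only finitely many morphisms $B \to \overline{M}_g$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Part (1) is Theorem~\ref{thm:main} with $T = \emptyset$. For (2), note that $\kappa$ is
the degree with respect to an ample class on $\overline{M}_g$. Over a finite field
there are only finitely many morphisms of bounded degree from $B$ to a projective
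scheme.
\end{proof}

\section{Rational points on moduli spaces of curves with Prym level structures}

In this section, $\ell \geq 3$ is an integer invertible in $k$, and $K = k(B)$ unless
stated otherwise. We call a graph \emph{$3$-edge-connected} if it is connected and
remains so after the removal of any one or two edges.

\begin{Lemma}[$p \nmid \ell$]
\label{lem:divisible}
Let $C$ be a smooth projective geometrically connected curve of genus at least $2$
over $K$ such that all $\ell$-torsion points of its Jacobian are $K$-rational. Then $C$
extends to a stable fibration over $B$. If the dual graph of a fiber is
$3$-edge-connected, then every node of this fiber has thickness divisible by $\ell$.
\end{Lemma}

\begin{proof}
By Raynaud's criterion \cite[Expos\'e~IX]{SGA7}, the Jacobian has semistable reduction
everywhere. Hence $C$ has stable reduction everywhere \cite{DM}.

Let $\Delta$ be the dual graph of a fiber. The inertia group acts trivially on the
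$\ell$-torsion. By the Picard--Lefschetz formula \cite[Expos\'e~IX]{SGA7}, the monodromy
pairing
\[
\langle \gamma, \gamma' \rangle = \sum_P n_P\,\gamma(P)\gamma'(P)
\]
on $H_1(\Delta,\ZZ)$ is therefore divisible by $\ell$. Here $\gamma(P)$ is the
coefficient of the edge $P$ in $\gamma$. Suppose that $\Delta$ is $3$-edge-connected,
and let $P$ be an edge. By Menger's theorem, its end points are joined by two
edge-disjoint paths avoiding $P$ (both empty if $P$ is a loop). Adding $P$ to each, we
obtain two cycles whose only common edge is $P$. Their pairing is $n_P$.
\end{proof}

From now on we also assume $p \neq 2$. Let $g \geq 2$, and put $G = (\ZZ/2)^{2g}$ and
$\tilde{g} = 2^{2g}(g-1)+1$. The topological content of the next lemma is due to
Looijenga \cite{Lo}. We include a proof for completeness.

\begin{Lemma}[$p \neq 2$]
\label{lem:connected}
Let $\widetilde{C} \to C$ be a geometrically connected \'etale $G$-covering of a smooth
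projective curve of genus $g$ over $K$. Then the dual graph of the stable reduction of
$\widetilde{C}$ at any point of $B$ is $3$-edge-connected.
\end{Lemma}

\begin{proof}
The stack of admissible $G$-coverings is smooth and proper over $\ZZ[1/2]$, and its
boundary is a relative normal crossing divisor \cite{ACV}. So the stable reduction is an
admissible $G$-covering of a stable curve of genus $g$, and it lifts to characteristic
zero with the same dual graph. We are thus reduced to the following topological
situation. The map $\widetilde{S} \to S$ is the covering of a closed surface of genus $g$
with group $G = H_1(S,\ZZ/2)$. On $S$ we are given disjoint, pairwise non-isotopic,
essential simple closed curves. We have to show that no one or two components of their
preimage separate $\widetilde{S}$.

First take one curve $e$, and consider the dual graph of its preimage. If $e$ is
non-separating, this graph has two vertices joined by $2^{2g-1} \geq 8$ edges. If $e$
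separates $S$ into pieces of genera $i$ and $g-i$, it is the complete bipartite graph on
$4^i$ and $4^{g-i}$ vertices. Both graphs are $3$-edge-connected. This settles the case
of one component, and the case of two components lying over the same curve.

Now let $\tilde{e}$ and $\tilde{e}'$ lie over distinct curves $e$ and $e'$. Since
$\tilde{e}'$ does not separate, it suffices to find a loop in $\widetilde{S}$ that avoids
the preimage of $e'$ and has non-zero intersection number with $\tilde{e}$.
Let $R$ be the component of $S \setminus e'$ containing $e$.
If $e$ does not separate $R$, take a loop in $R$ crossing $e$ once, and lift its square.

Otherwise $e$ cuts $R$ into two pieces $R_1$ and $R_2$. Let $G_i \subset G$ be the image
of $H_1(R_i,\ZZ/2)$, and $G_e$ the subgroup generated by the class of $e$.
We have $G_i \neq G_e$. This is clear if $R_i$ has positive genus. If $R_i$ has genus
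zero, it is a pair of pants bounded by $e$ and two copies of $e'$; then the class of $e$
is zero and that of $e'$ is not. Consider the finite graph whose vertices are the
components over $R_1$ and $R_2$ and whose edges are the components over $e$. Its vertices
have valence $[G_i : G_e] \geq 2$, so it contains a cycle. As $G$ acts transitively on the
edges, some cycle contains $\tilde{e}$. This cycle gives the required loop.
\end{proof}

Let $\mathcal{P}_{g,\ell}$ be the moduli space over $\ZZ[1/2\ell]$ of smooth curves
$\widetilde{C}$ of genus $\tilde{g}$, equipped with a free action of $G$ and with a basis
of the $\ell$-torsion of the Jacobian. Since $\ell \geq 3$, these objects have no
automorphisms. So $\mathcal{P}_{g,\ell}$ is a smooth quasi-projective scheme, finite and
\'etale over the moduli stack of smooth curves of genus $g$.
Its tangent space at a point is
$H^1(\widetilde{C},T_{\widetilde{C}})^G \subset H^1(\widetilde{C},T_{\widetilde{C}})$.
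Hence a point $x \in \mathcal{P}_{g,\ell}(K)$, viewed as a rational map from $B$, has
$dx \neq 0$ if and only if the corresponding curve $\widetilde{C}$ has non-zero
Kodaira--Spencer class. Let $h(x)$ be the invariant $\kappa$ of the stable fibration of
genus $\tilde{g}$ extending $\widetilde{C}$.

\begin{Theorem}[$p \nmid 2\ell$]
\label{thm:BL}
Assume that $(g,\ell) \neq (2,3)$.
\begin{enumerate}
\item[(1)] Every $x \in \mathcal{P}_{g,\ell}(k(B))$ with $dx \neq 0$ satisfies
\[
0 < h(x) \leq 208(\tilde{g}-1)^2(b-1).
\]
\item[(2)] If $K$ is a global function field of characteristic $p$ with field of constants
$\FF$, then there is a finite set $\Lambda \subset \mathcal{P}_{g,\ell}(K)$ with
\[
\mathcal{P}_{g,\ell}(K) =
\mathcal{P}_{g,\ell}(\FF) \cup \bigcup_{n \geq 0} \Fr^n(\Lambda),
\]
where $\Fr$ is the Frobenius endomorphism of $\mathcal{P}_{g,\ell} \otimes \FF_p$.
\item[(3)] Every rational map from an abelian variety over $k$ to
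$\mathcal{P}_{g,\ell} \otimes k$ is constant.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) By Lemmas~\ref{lem:divisible} and \ref{lem:connected}, all nodes of the stable
fibration extending $\widetilde{C}$ have thickness at least $\ell$. If $g \geq 3$, then
$\tilde{g} \geq 129$, and condition (iii) of Theorem~\ref{thm:A} holds. If $g = 2$, then
$\tilde{g} = 17$ and $\ell \geq 4$, and condition (ii) holds. So we can apply
Corollary~\ref{cor:campana}.

\medskip
(2) Let $\Lambda$ be the set of points with $dx \neq 0$. The morphism
$\mathcal{P}_{g,\ell} \to \overline{M}_{\tilde{g}}$ is quasi-finite, so $\Lambda$ is finite
by Corollary~\ref{cor:campana}. Let $x$ be any non-constant point, and take coordinates on
an affine open subset of $\mathcal{P}_{g,\ell} \otimes \FF_p$ containing it. If $dx = 0$,
then all coordinates of $x$ lie in $K^p$, so $x = \Fr(x')$ for some
$x' \in \mathcal{P}_{g,\ell}(K)$. Since $\bigcap_n K^{p^n} = \FF$, repeating this step leads
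to a point of $\Lambda$.

\medskip
(3) Let $\phi : J \dashrightarrow \mathcal{P}_{g,\ell} \otimes k$ be a non-constant rational
map from an abelian variety. If $p > 0$, we extract $p$-th roots of the coordinates in
$k(J)$ as in (2). So we may assume that $d\phi \neq 0$. Choose an invariant vector field
$\partial$ with $d\phi(\partial) \neq 0$. Let $B \subset J$ be a smooth complete intersection
curve of very ample divisors, tangent to $\partial$ at the origin ($B = J$ if $\dim J = 1$).

The induced rational map $J \dashrightarrow \overline{M}_{\tilde{g}}$ is non-constant, and is
defined outside a closed subset of codimension at least two. The ample class defining $\kappa$
pulls back to the class of a non-zero effective $\QQ$-divisor $M$ on $J$, and
$(M \cdot B) > 0$.

Let $n$ be an integer invertible in $k$. For a general $a \in J(k)$, the morphism $B \to J$
given by $z \mapsto nz + a$ avoids that closed subset. Its composition with $\phi$ is a point
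$x_n \in \mathcal{P}_{g,\ell}(k(B))$ with $dx_n \neq 0$ and $h(x_n) = n^2(M \cdot B)$.
For large $n$, this contradicts (1).
\end{proof}

Since a curve of geometric genus $0$ or $1$ is dominated by an elliptic curve, this proves
Theorem~\ref{thm:B}.

\appendix

\section{A pencil with nodes of thickness two}

Here we show that the number $3$ in Theorem~\ref{thm:A} cannot be lowered.

\begin{Proposition}[$p \neq 2$]
\label{prop:example}
For every $g \geq 2$ and every smooth projective curve $B$, there are stable fibrations of
genus $g$ over $B$ with non-zero Kodaira--Spencer class, with all thicknesses at least $2$,
and with $\kappa$ arbitrarily large.
\end{Proposition}

\begin{proof}
Choose $2g+2$ lines $x = a_i t + b_i$ in the $(t,x)$-plane, with distinct slopes, such that
the intersection points of distinct pairs of lines have distinct $t$-coordinates. Consider the
family of hyperelliptic curves
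\[
y^2 = \prod_{i=1}^{2g+2} (x - a_i t - b_i).
\]
The substitution $x = tx'$, $y = t^{g+1}y'$ shows that it has good reduction at $t = \infty$.
Every singular fiber is irreducible with one node, so we obtain a stable fibration over
$\PP^1$. At a node, the total space is a double covering of the plane branched along two
transversal lines. This is a singularity of type $A_1$, so the thickness is $2$.

A local equation of the boundary of the moduli stack pulls back to a function with a double
zero. As $p \neq 2$, its differential is non-zero. Hence the Kodaira--Spencer class is
non-zero, and $\kappa > 0$.

Finally, pull this fibration back by a separable morphism $B \to \PP^1$ of large degree $N$.
The Kodaira--Spencer class remains non-zero, all thicknesses are even, and $\kappa$ is
multiplied by $N$.
\end{proof}

\end{document}
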